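# Prescribed centralizers and optimally mixing states on type III₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a type III₁ factor with separable predual. We show that every amenable tracial von Neumann algebra $A$ with separable predual is the centralizer of a norm dense set of faithful normal states on $M$. These states can be chosen so that $L^2(M)\ominus L^2(A)$ is a coarse $A$-bimodule on which the modular group has countable Lebesgue spectrum. Their correlations can be made to decay at every rate that the KMS condition permits. The case $A=\mathbb C$ answers a question of Marrakchi and Vaes.

## 1. Introduction

All von Neumann algebras have separable predual, and all inclusions are unital. We write $M_\psi$ for the centralizer of a faithful normal state $\psi$, and $\lambda$ for the regular representation of $\mathbb R$.

### Previous results

Houdayer [Ho09] proved that type III₁ free Araki–Woods factors have trivial bicentralizer. By Haagerup's theorem [Ha87], they therefore carry a faithful normal state with $(M_\psi)'\cap M=\mathbb C$. For the factor associated with $\lambda$, he deduced from solidity that this $M_\psi$ is the hyperfinite II₁ factor $R$. The strongest related results known to me are the following.

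* Houdayer and Marrakchi [HM26, Theorem C] proved that every type III₁ factor has trivial bicentralizer, and hence a state with irreducible centralizer. Zhou [Zh26] gave another proof. He also proved the relative bicentralizer conjecture, for which he reports independent concurrent work by OpenAI.
* By Houdayer and Popa [HP19], it follows that every type III₁ factor contains a singular maximal abelian subalgebra with expectation.
* Marrakchi and Vaes [MV24] proved that a generic state on a type III₁ factor has trivial centralizer, and hence a weakly mixing modular group. They asked [MV24, Open problem 4.1] whether one can always make the modular group on $L^2(M)\ominus\mathbb C$ mixing, or even a multiple of $\lambda$.
* Ueda [Ue11, Proposition 2.4] showed that every tracial algebra is the centralizer of a state on *some* type III₁ factor.
* Popa [Po21] proved that every II₁ factor $M$ contains a copy of $R$ such that $L^2(M)\ominus L^2(R)$ is a coarse bimodule.

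### New results

A **rate** is a nondecreasing function $g:[0,\infty)\to[0,\infty)$ with
$$\int_0^\infty g(t)e^{-\pi t}\,dt<\infty .\tag{1}$$
An example is $g(t)=e^{\pi t}/(1+t)^2$.

**Theorem A.** *Let $M$ be a type III₁ factor, and let $A$ be an amenable von Neumann algebra with a faithful normal tracial state $\tau$. Let $X\subset M$ be countable and let $g$ be a rate. The faithful normal states $\psi$ with the following three properties are norm dense in the normal state space of $M$.*

1. *$(M_\psi,\psi)\cong(A,\tau)$.*
2. *Identifying $M_\psi$ with $A$, there is a unitary*
$$L^2(M)\ominus L^2(A)\;\cong\;L^2(A)\otimes L^2(A)\otimes L^2(\mathbb R)\otimes\ell^2 .$$
*It carries the left and right actions of $A$ to the left action on the first leg and the right action on the second leg. It carries $\Delta_\psi^{it}$ to $1\otimes1\otimes\lambda_t\otimes1$.*
3. *Let $E:M\to A$ be the $\psi$-preserving expectation and put $x^\circ=x-E(x)$. For all $x,y\in X$,*
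$$\sup_{a,b\in A,\ \|a\|,\|b\|\le1}\big|\psi\big(y^{\circ*}a\,\sigma_t^\psi(x^\circ)\,b\big)\big|=O\big(e^{-g(|t|)}\big).$$

**Corollary B.** *On every type III₁ factor $M$, each of the following classes of faithful normal states is norm dense:*

1. *the states whose modular group on $L^2(M)\ominus\mathbb C$ is an infinite multiple of $\lambda$, and in particular is mixing;*
2. *the states whose centralizer is an irreducible copy of $R$ with coarse orthogonal complement;*
3. *the states whose centralizer is a singular maximal abelian subalgebra of $M$ with coarse orthogonal complement.*

Theorem A is optimal in both $A$ and $g$.

**Proposition C.**

1. *Let $M$ be the amenable III₁ factor, or a free Araki–Woods factor of a weakly mixing representation. The centralizers of faithful normal states on $M$ are, up to isomorphism, exactly the amenable tracial algebras.*
2. *Let $\psi$ be a faithful normal state on any von Neumann algebra, let $x\neq0$, and let $g\geq 0$ be nondecreasing. If $\psi(x^*\sigma^\psi_t(x))=O(e^{-g(|t|)})$, then (1) holds.*

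We prove a more general theorem, for inclusions and for nontracial subalgebras. Let $\rho$ be a faithful normal state on $P$. Call $(P,\rho)$ **filtered** if $P$ is generated by finite-dimensional $\sigma^\rho$-invariant subalgebras $\mathbb C=P_0\subset P_1\subset\cdots$. Amenable tracial algebras are filtered by [Co76]. So are infinite tensor products of matrix algebras with product states.

Let $N\subset M$ be an inclusion with a faithful normal expectation $E_N$, where $N$ is a type III₁ factor. We assume:

> **(H)** There is a faithful normal state $\varphi_*$ on $N$ with $(N_{\varphi_*})'\cap M=\mathbb C$.

A state $\varphi$ on $M$ is **admissible** if it is faithful and normal and $\varphi=\varphi\circ E_N$.

**Theorem D.** *Assume (H). Let $(P,\rho)$ be filtered, $X\subset M$ countable, $g$ a rate, $\psi_0$ admissible and $\varepsilon>0$. There are an admissible state $\psi$ with $\|\psi-\psi_0\|\le\varepsilon$, an embedding $P\subset N$ with $\psi|_P=\rho$, and a $\psi$-preserving expectation $E:M\to P$ such that:*

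1. *There is an isomorphism of $P$-bimodules*
$$L^2(M)\ominus L^2(P)\cong L^2(P)\otimes L^2(P)\otimes L^2(\mathbb R)\otimes\ell^2$$
*carrying $\Delta_\psi^{it}$ to $\Delta_\rho^{it}\otimes\Delta_\rho^{it}\otimes\lambda_t\otimes1$.*
2. *Put $\zeta_x=(x-E(x))\xi_\psi$. For all $x,y\in X$,*
$$\sup_{a,b\in P,\ \|a\|,\|b\|\le1}|\langle a(\Delta_\psi^{it}\zeta_x)b,\zeta_y\rangle|=O(e^{-g(|t|)}).$$

For $N=M$, hypothesis (H) always holds, by [HM26, Theorem C] and [Ha87, Theorem 3.1]. For free Araki–Woods factors, [Ho09] suffices. Thus triviality of the bicentralizer is an input here and is not reproved. For inclusions, (H) is also necessary, as the case $(P,\rho)=(R,\tau)$ shows.

### Method

We perturb a state by a density that lies in its centralizer and is in general position. This multiplies all centered correlation functions by one explicit, rapidly decaying function. The formula holds only approximately, and only on bounded time intervals. We therefore choose the *next* multiplier before making the *current* approximation, so that it suppresses the uncontrolled error at large times.

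Building a subalgebra from finite-dimensional pieces in general position follows Popa [Po81, Po21]. Combining Connes–Størmer transitivity with local quantization to perturb a state is an idea from [MV24].

## 2. Conventions and quoted results

We work in the standard form, with inner products linear in the first variable. We write $\zeta b=Jb^*J\zeta$ and $\|x\|_\varphi=\|x\xi_\varphi\|$. If $b$ is $\sigma^\varphi$-analytic, then $\xi_\varphi b=\sigma^\varphi_{-i/2}(b)\xi_\varphi$. Hence
$$\|xb\|_\varphi\le\|\sigma^\varphi_{i/2}(b)\|\,\|x\|_\varphi .\tag{2}$$
Fourier transforms are $\hat\mu(t)=\int e^{its}d\mu(s)$.

We freely use Takesaki's theorem [Ta03]: a subalgebra is $\sigma^\varphi$-invariant if and only if it is the range of a $\varphi$-preserving expectation, and $\sigma^\varphi$ then restricts to its modular group. We also use three further facts.

**(F1) Transitivity** [CS78]. On a type III₁ factor, the unitary orbit of any faithful normal state is norm dense in the normal states.

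**(F2) Local quantization** ([Po94, Appendix A.1]; see also [Po95]). Let $Q$ be a II₁ factor, $F\subset Q$ finite and $\eta>0$. There is a finite partition of unity $(p_j)$ by projections of $Q$ with $\|\sum_jp_jqp_j-\tau(q)\|_2<\eta$ for all $q\in F$.

**(F3) Continuity** [Ta03, §IX.1]. If faithful normal states $\varphi_k$ converge in norm to a faithful state $\varphi$, then $\sigma_t^{\varphi_k}(x)\to\sigma_t^\varphi(x)$ strongly, locally uniformly in $t$.

In Sections 3–7 we assume (H).

## 3. Finite-dimensional subalgebras in general position

Let $B$ be finite-dimensional with a faithful state $\rho$. A **realization** of $(B,\rho)$ is a pair $\mathfrak r=(\theta,\varphi)$ such that $\theta:B\to N$ is an embedding, $\varphi$ is admissible, $\varphi\circ\theta=\rho$, and $\theta(B)$ is $\sigma^\varphi$-invariant. Then $\sigma_t^\varphi\circ\theta=\theta\circ\sigma^\rho_t$.

The $\varphi$-preserving expectation $E:M\to\theta(B)$ is determined by
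$$\rho\big(b^*\theta^{-1}(E(x))\big)=\varphi(\theta(b)^*x)\qquad(b\in B).\tag{3}$$
For fixed $\theta$, it therefore depends norm continuously on $\varphi$.

Fix an embedding $B\subset N$, and let $\mathcal R(B)$ be the set of states that make it a realization. Call $\varphi\in\mathcal R(B)$ **large** if $N\cap M_\varphi$ contains a finite direct sum $Q$ of II₁ factors with $Q'\cap M=B$.

**Lemma 1.**

1. *The large states are dense in $\mathcal R(B)$.*
2. *Let $(C,\rho)\supset(B,\rho)$ be finite-dimensional, with a $\rho$-preserving expectation onto $B$. The states $\chi$ occurring in realizations $(\pi,\chi)$ of $C$ with $\pi|_B=\mathrm{id}$ form a dense subset of $\mathcal R(B)$.*

*Proof.* Choose matrix units $e^i_{kl}$ for $B$ that diagonalize $\rho$, and put $e_i=e^i_{11}$. The faithful normal expectations $N\to B$ are the maps $x\mapsto\sum\varphi_i(e^i_{1k}xe^i_{l1})e^i_{kl}$, where the $\varphi_i$ are faithful normal states on $e_iNe_i$. So $\mathcal R(B)$ consists of the states
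$$\varphi(x)=\sum_{i,k}\rho(e^i_{kk})\,\varphi_i\big(e^i_{1k}E_N(x)e^i_{k1}\big).\tag{4}$$
Applying (F1) in each $e_iNe_i$ shows that every orbit of $\mathcal U(B'\cap N)$ in $\mathcal R(B)$ is dense. The two sets in the lemma are invariant under this group. It suffices to show that they are nonempty.

(1) The algebra $N_{\varphi_*}$ is a finite factor that is irreducible in $N$, so it is of type II₁. Choose isometries $v_i\in N$ with $v_iv_i^*=e_i$, and take $\varphi_i=\varphi_*(v_i^*\,\cdot\,v_i)$ in (4). Put
$$Q=\bigoplus_i\Big\{\sum_ke^i_{k1}v_iqv_i^*e^i_{1k}:q\in N_{\varphi_*}\Big\}.$$
Then $Q$ centralizes $\varphi$, and (H) gives $Q'\cap M=B$.

(2) Any two embeddings of $B$ in the type III factor $N$ are unitarily conjugate. Hence the given embedding extends to $C$. Formula (4) for $C$ gives a realization of $C$. Its state lies in $\mathcal R(B)$ because $B$ is $\sigma^\rho$-invariant. ∎

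For the next two lemmas, fix a large state $\varphi$, an algebra $Q$ as in the definition, and the $\varphi$-preserving expectation $E:M\to B$. For a finite partition of unity $\mathfrak p=(p_j)$ in $Q$, put $D_{\mathfrak p}(x)=\sum_j p_jxp_j$. These maps are orthogonal projections for $\|\cdot\|_\varphi$, and they decrease under refinement.

**Lemma 2.** *There are partitions $\mathfrak p_n$ in $Q$ with $\max_{p\in\mathfrak p_n}\varphi(p)\to0$ and $D_{\mathfrak p_n}(x)\to E(x)$ strongly for all $x\in M$.*

*Proof.* We have $D_{\mathfrak p}(x)-E(x)=D_{\mathfrak p}(x-E(x))$. By separability, it suffices to make this small in $\|\cdot\|_\varphi$ for finitely many $x$. A further refinement then makes every $\varphi(p)$ small.

The von Neumann algebra $L=\operatorname{span}(QB)$ is $\sigma^\varphi$-invariant. Write $x-E(x)=x'+x''$, where $x'=E_L(x)-E(x)$ and $x''\perp L$.

On $Q$, the map $E$ is the center-valued trace. So $x'$ is a finite sum of elements $bq$, with $b\in B$ and $q$ of trace zero in a summand of $Q$. By (F2), some partition $\mathfrak p$ makes all the $D_{\mathfrak p}(x')$ small. They stay small under refinement.

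For the $x''$ we use the argument of [Po81]. Let $y$ be the finite tuple of the elements $D_{\mathfrak p}(x'')$, with the Hilbert direct sum norm. Its entries are orthogonal to $L$, since $D_{\mathfrak p}(L)\subset L$. The algebra $Q_{\mathfrak p}=\bigoplus p_jQp_j$ has relative commutant $\bigoplus p_jB\subset L$ in $M$. Hence the element of minimal norm in the closed convex hull of $\{vyv^*:v\in\mathcal U(Q_{\mathfrak p})\}$ is orthogonal to $y$.

If $y\ne0$, there is therefore $v\in\mathcal U(Q_{\mathfrak p})$ with $\|vyv^*-y\|_\varphi>\|y\|_\varphi$. We may take $v$ with finite spectrum. Refine $\mathfrak p$ to $\mathfrak p'$ by the spectral projections of $v$. Since $\|vyv^*-y\|_\varphi\le2\|y-D_{\mathfrak p'}y\|_\varphi$, we get $\|D_{\mathfrak p'}y\|_\varphi^2\le\frac34\|y\|_\varphi^2$. Iterating finishes the proof. ∎

**Lemma 3.** *Given $\eta>0$ and finitely many quadruples $(y,c,x,d)$ in $M$ with $E(x)=0$, there is $u\in\mathcal U(Q)$ such that, for each of them,*
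$$\big|\varphi(y^*\,ucu^*\,x\,udu^*)-\varphi(y^*E(c)xE(d))\big|<\eta .$$

*Proof.* Put $\Phi(u)=\varphi(y^*ucu^*xudu^*)$. Take $\mathfrak p_n=(p_j)$ from Lemma 2 and write $D_n=D_{\mathfrak p_n}$. Let $u_n=\sum_je^{i\vartheta_j}p_j$, where the $\vartheta_j$ are independent and uniform on $[0,2\pi]$. It suffices to show that $\Phi(u_n)\to\varphi(y^*E(c)xE(d))$ in probability.

*The mean.* The mean of $e^{i(\vartheta_j-\vartheta_k+\vartheta_l-\vartheta_m)}$ is $1$ if $(j,l)=(k,m)$ or $(j,l)=(m,k)$, and is $0$ otherwise. So the mean of $u_ncu_n^*xu_ndu_n^*$ is
$$D_n(c)\,x\,D_n(d)+D_n\big(cD_n(x)d\big)-D_n(c)D_n(x)D_n(d).$$
This converges strongly to $E(c)xE(d)$, because $D_n(x)\to0$ strongly.

*The variance.* Suppose first that $c,x,d$ are analytic. The derivative $\partial_{\vartheta_j}\Phi(u_n)$ is a sum of four terms $\pm i\varphi(ap_jb)$. Here $ab$ is the word $y^*u_ncu_n^*xu_ndu_n^*$, cut just before an occurrence of $u_n^{\pm1}$, and $a,b$ do not depend on $j$. By (2),
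$$\sum_j|\varphi(ap_jb)|^2\le\sum_j\|p_jb\|_\varphi^2\|p_ja^*\|_\varphi^2\le\|\sigma^\varphi_{i/2}(b)\|^2\|a\|^2\max_j\varphi(p_j).$$
Since $u_n\in M_\varphi$, the two norms on the right are bounded independently of $n$ and $\vartheta$. The Poincaré inequality on the torus, $\operatorname{Var}\Phi\le\sum_j\|\partial_{\vartheta_j}\Phi\|_{L^2}^2$, gives $\operatorname{Var}\Phi(u_n)\to0$.

In general, approximate $d$, then $x$, then $c$ in $\|\cdot\|_\varphi$ by analytic elements. By (2), this approximates $\Phi$ uniformly on $\mathcal U(Q)$. So the variance tends to $0$ in all cases. ∎

## 4. The perturbation step

Let $\mathfrak r=(\theta,\varphi)$ be a realization of $(B,\rho)$, and put $x^\circ=x-E(x)$. Define $K^{\mathfrak r}_{x,y}(t)\in(B\otimes B^{\rm op})_*$ by
$$\begin{aligned}K^{\mathfrak r}_{x,y}(t)(a\otimes b^{\rm op})&=\big\langle\theta(a)(\Delta_\varphi^{it}x^\circ\xi_\varphi)\theta(b),\,y^\circ\xi_\varphi\big\rangle\\&=\varphi\big(y^{\circ*}\,\theta(a)\,\sigma_t^\varphi(x^\circ)\,\theta(\sigma^\rho_{-i/2}(b))\big).\end{aligned}\tag{5}$$
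This is sesquilinear in $(x,y)$ and continuous in $t$. Its norm is at most $\|x\|\|y\|$.

Let $\mathcal P$ be the set of probability measures $\mu$ on $\mathbb R$ with $\int e^sd\mu=1$. For $\mu\in\mathcal P$ put
$$\Lambda(\mu)=\int|e^s-1|\,d\mu(s).$$
Let $\nu_\mu$ be the law of $s-s'$, where $s$ and $s'$ are independent with laws $\mu$ and $e^s\mu$. Thus
$$\hat\nu_\mu(t)=\int e^{its}d\mu(s)\int e^{(1-it)s}d\mu(s).$$
If $\Lambda(\mu)\to0$, then $\nu_\mu$ tends weakly to the point mass at $0$.

**Proposition 4.** *Let $(B,\rho)\subset(C,\rho)$ be finite-dimensional, with $\rho$-preserving expectation $\mathbb E:C\to B$. Let $\mathfrak r=(\theta,\varphi)$ realize $B$, let $\mu\in\mathcal P$, and let $F\subset M$ be finite. There are realizations $\mathfrak r^k=(\theta^k,\varphi^k)$ of $C$, with $\theta^k|_B=\theta$, such that as $k\to\infty$:*

* **(a)** $\limsup\|\varphi^k-\varphi\|\le\Lambda(\mu)$.
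* **(b)** $\varphi^k(a)\ge\gamma\varphi(a)-\int(\gamma-e^s)_+d\mu-o(1)$, *uniformly over $0\le a\le1$ in $M$ and $0<\gamma\le1$.*
* **(c)** $K^{\mathfrak r^k}_{x,y}(t)\to\hat\nu_\mu(t)\,K^{\mathfrak r}_{x,y}(t)\circ(\mathbb E\otimes\mathbb E^{\rm op})$ *for $x,y\in F$, in norm and locally uniformly in $t$.*

*Proof.* Approximate the function $e^s$ in $L^1(\mu)$ by strictly positive simple functions of integral $1$. The laws of their logarithms lie in $\mathcal P$. They approximate $\Lambda(\mu)$, the integrals in (b) uniformly in $\gamma$, and $\hat\nu_\mu$ locally uniformly. By a diagonal argument, we may therefore assume that $\mu$ has finite support.

Identify $B$ with $\theta(B)$. Let $\tilde C=C\otimes L^\infty(\mu)$, with the state $\rho\otimes\mu$ and the expectation $\tilde{\mathbb E}=\mathbb E\otimes\mu$ onto $B$. Let $h\in L^\infty(\mu)$ be the function $e^s$.

**Step 1.** *There are realizations $(\pi_k,\chi_k)$ of $\tilde C$, with $\pi_k|_B=\mathrm{id}$ and $\|\chi_k-\varphi\|\to0$, such that*
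$$\chi_k\big(y_k^*\pi_k(c)x_k\pi_k(d)\big)\to\varphi\big(y^*\tilde{\mathbb E}(c)x\tilde{\mathbb E}(d)\big)\tag{6}$$
*for all $c,d\in\tilde C$ and all bounded sequences $x_k\to x$, $y_k\to y$ converging strongly with $E(x)=0$.*

By Lemma 1, choose large states $\varphi'_k\in\mathcal R(B)$ with $\|\varphi_k'-\varphi\|<1/k$. Let $Q_k$ and $E_k'$ be their associated algebras and expectations. Also choose realizations $(\pi'_k,\chi'_k)$ of $\tilde C$ with $\pi_k'|_B=\mathrm{id}$ and $\|\chi_k'-\varphi_k'\|<1/k$. By (3), $E_k'\to E$ and $E_k'\circ\pi_k'\to\tilde{\mathbb E}$ in norm.

Fix a $\|\cdot\|_\varphi$-dense sequence $(z_j)$ in $M$ and a basis of $\tilde C$. Apply Lemma 3 to $\varphi_k'$, with $\eta=1/k$ and the quadruples
$$\big(z_i,\ \pi_k'(c),\ z_j-E_k'(z_j),\ \pi_k'(d)\big),$$
where $i,j\le k$ and $c,d$ run over the basis. This gives $u_k\in\mathcal U(Q_k)$. Put
$$\pi_k=\operatorname{Ad}u_k\circ\pi_k',\qquad\chi_k=\chi_k'\circ\operatorname{Ad}u_k^* .$$
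The unitary $u_k$ commutes with $B$ and centralizes $\varphi_k'$. So $\pi_k|_B=\mathrm{id}$ and $\|\chi_k-\varphi_k'\|<1/k$.

It follows that (6) holds for the constant sequences $y_k=z_i$ and $x_k=z_j-E(z_j)$. The general case follows from $\|\chi_k-\varphi\|\to0$ and the following consequence of (2):
$$|\chi_k(y^*\pi_k(c)x\pi_k(d))|\le\|c\|\,\|\sigma^{\rho\otimes\mu}_{i/2}(d)\|\,\|x\|_{\chi_k}\|y\|_{\chi_k}.$$

**Step 2.** The element $h_k=\pi_k(1\otimes h)\in N$ is positive and invertible, and it centralizes $\chi_k$. Put
$$\theta^k=\pi_k|_C,\qquad\varphi^k=\chi_k(h_k\,\cdot\,).$$
Then $\sigma_t^{\varphi^k}=\operatorname{Ad}h_k^{it}\circ\sigma_t^{\chi_k}$, and $h_k$ commutes with $\theta^k(C)$. Hence $(\theta^k,\varphi^k)$ realizes $C$.

We have $\|\varphi^k-\chi_k\|\le\chi_k(|h_k-1|)=\Lambda(\mu)$, which gives (a). The inequality $h_k\ge\gamma-(\gamma-h_k)_+$, between elements of the centralizer of $\chi_k$, gives (b).

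Let $E^k$ be the $\varphi^k$-preserving expectation onto $\theta^k(C)$, and let $x^\circ=x-E(x)$. By (6),
$$\varphi^k(\theta^k(c)^*x^\circ)=\chi_k(\pi_k(c^*\otimes h)x^\circ)\to0\qquad(c\in C).$$
So $\|E^k(x^\circ)\|\to0$ by (3). Therefore $x_k:=x-E^k(x)\to x^\circ$ in norm, and likewise $y_k:=y-E^k(y)\to y^\circ$.

Let $t_k\to t$ and $a,b\in C$. By (5),
$$K^{\mathfrak r^k}_{x,y}(t_k)(a\otimes b^{\rm op})=\chi_k\Big(y_k^*\,\pi_k(a\otimes h^{it_k})\,\sigma^{\chi_k}_{t_k}(x_k)\,\pi_k\big(\sigma^\rho_{-i/2}(b)\otimes h^{1-it_k}\big)\Big).$$
Here $h^{it_k}\to h^{it}$ in norm, and $\sigma^{\chi_k}_{t_k}(x_k)\to\sigma_t^\varphi(x^\circ)$ strongly by (F3). By (6), the limit is
$$\mu(h^{it})\,\mu(h^{1-it})\;\varphi\big(y^{\circ*}\,\mathbb E(a)\,\sigma_t^\varphi(x^\circ)\,\sigma^\rho_{-i/2}(\mathbb E(b))\big).$$
Since $C$ is finite-dimensional and the convergent sequence $(t_k)$ was arbitrary, (c) follows. ∎

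## 5. Multipliers with optimal decay

Fix a rate $g$. Call $\mu\in\mathcal P$ **good** if $\nu_\mu$ has a bounded, continuous, strictly positive density and $e^{g(|t|)}\hat\nu_\mu(t)\to0$ as $|t|\to\infty$.

**Lemma 5.** *There are good measures with $\Lambda(\mu)$ arbitrarily small.*

*Proof.* Let $\Sigma=\{-\frac12<\operatorname{Im}z<0\}$. By the Paley–Wiener theorem, $f\mapsto\hat f$ identifies $L^2(\mathbb R,(1+e^s)ds)$ with the Hardy space $H^2(\Sigma)$. Up to a constant, the norm becomes the $L^2$-norm on the two boundary lines.

Harmonic measure $\varpi$ at $-i/4$ has density $1/\cosh(2\pi t)$ on each boundary line. By (1), the function $g(2|t|)$ is $\varpi$-integrable. So for each $m\in\mathbb N$ there is an outer function $G_m$ on $\Sigma$ with $|G_m|\le1$, with $G_m(-i/4)>0$, and with modulus
$$\exp\big(-(g(2|t|)-m)_+\big)$$
almost everywhere on both boundary lines. By dominated convergence, $G_m(-i/4)\to1$. Hence
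$$\int|G_m-1|^2d\varpi\le2-2G_m(-i/4)\to0 .$$
Along a subsequence, $G_m\to1$ almost everywhere on the boundary.

Take a unit vector $f\in L^2(\mathbb R)$ supported in a small interval around $0$, and define $f_m$ by $\hat f_m=G_m\hat f$. Along the subsequence, $f_m\to f$ in $L^2((1+e^s)ds)$. Moreover,
$$\Big|\int e^{its}|f_m(s)|^2ds\Big|\le\frac1{2\pi}\int|\hat f_m(r+t)||\hat f_m(r)|\,dr\le e^{m-g(|t|)},$$
because one of $|r|$ and $|r+t|$ is at least $|t|/2$.

Normalizing $|f_m|^2ds$ gives probability measures whose Fourier transforms are $O(e^{-g(|t|)})$ and for which the integral of $|e^s-1|$ is arbitrarily small. Convolve such a measure with a centered Gaussian of small variance, and then translate it so that $e^s$ has integral $1$. The resulting $\mu\in\mathcal P$ still has $\Lambda(\mu)$ as small as we wish. It is good, because of the Gaussian factor and because $|\hat\nu_\mu|\le|\hat\mu|$. ∎

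## 6. Correlations as normal functionals

Fix a filtered $(P,\rho)$. Put $S=P\,\bar\otimes\,P^{\rm op}$ and $S_n=P_n\otimes P_n^{\rm op}$. Let
$$\mathcal S=S\rtimes_\alpha\mathbb R,\qquad\alpha_t=\sigma_t^\rho\otimes(\sigma_t^\rho)^{\rm op},$$
with canonical unitaries $W_t$. This algebra acts faithfully and normally on
$$\mathcal L=L^2(P)\otimes L^2(P)\otimes L^2(\mathbb R),\qquad W_t=\Delta_\rho^{it}\otimes\Delta_\rho^{it}\otimes\lambda_t .$$

The state-preserving expectation $S\to S_n$ extends to a faithful normal expectation $\mathcal S\to\mathcal S_n:=S_n\rtimes\mathbb R$ that fixes each $W_t$. Composing with these expectations gives compatible isometric inclusions $(S_n)_*\subset S_*$ and $(\mathcal S_n)_*\subset\mathcal S_*$. A functional $\Omega\in\mathcal S_*$ is determined by its coefficients
$$\Omega(t):=\Omega(\,\cdot\,W_t)\in S_* .$$

Since $S_n$ is finite-dimensional, $\alpha_t|_{S_n}=\operatorname{Ad}w^{it}$ for some positive invertible $w\in S_n$. Thus $\mathcal S_n\cong L^\infty(\mathbb R;S_n)$, with $W_t$ corresponding to $s\mapsto e^{its}w^{it}$. An element $\Omega\in(\mathcal S_n)_*$ is then an integrable function $s\mapsto\Omega_s\in(S_n)_*$, and
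$$\Omega(t)(Tw^{-it})=\int e^{its}\,\Omega_s(T)\,ds\qquad(T\in S_n).\tag{7}$$
For a probability measure $\nu$, the convolution $\nu*\Omega$ has coefficients $\hat\nu(t)\Omega(t)$. By continuity of translation in $L^1$,
$$\|\nu_\mu*\Omega-\Omega\|\to0\quad\text{as }\Lambda(\mu)\to0.\tag{8}$$

**Lemma 6.** *Let $\mu$ be good and put $\nu=\nu_\mu$.*

1. *For each realization $\mathfrak r$ of $P_n$ and all $x,y\in M$, there is $\Omega^{\mathfrak r,\mu}_{x,y}\in(\mathcal S_n)_*$ with coefficients $\hat\nu(t)K^{\mathfrak r}_{x,y}(t)$. It is positive when $x=y$.*
2. *For each such $\mathfrak r$ and each $m$, there are $z_1,\dots,z_m\in M$ such that $[T_{ij}]\mapsto\sum_{i,j}\Omega^{\mathfrak r,\mu}_{z_j,z_i}(T_{ij})$ is a faithful positive functional on $M_m(\mathcal S)$.*
3. *Let $\mathfrak r^k$ be realizations of $P_n$ and let $\Omega\in(\mathcal S_n)_*$ be positive. If $K^{\mathfrak r^k}_{x,x}(t)\to\Omega(t)$ for every $t$, then $\|\Omega^{\mathfrak r^k,\mu}_{x,x}-\nu*\Omega\|\to0$.*

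*Proof.* Let $q$ be the density of $\nu$, and write $\mathfrak r=(\theta,\varphi)$. Let $\Pi$ be the left-right representation of $S_n$ on $L^2(M)\ominus L^2(\theta(P_n))$. The unitaries $\Pi(w^{-it})\Delta_\varphi^{it}$ form a one-parameter group that commutes with $\Pi(S_n)$. Write this group as $\int e^{its}d\mathsf e(s)$.

(1) Define an $(S_n)_*$-valued measure by
$$\mathsf m_{x,y}(\cdot)(T)=\langle\Pi(T)\mathsf e(\cdot)x^\circ\xi_\varphi,y^\circ\xi_\varphi\rangle.$$
Its Fourier transform, evaluated at $T$, is $K^{\mathfrak r}_{x,y}(t)(Tw^{-it})$. By (7), the integrable function $q*\mathsf m_{x,y}$ is the required functional.

(2) The space $V=\{x^\circ\xi_\varphi:x\in M\}$ is an algebraic $S_n$-module. For nonzero projections $e,f\in\theta(P_n)$, the space $eNf$ is infinite-dimensional, while the expectation onto $\theta(P_n)$ has finite rank. Taking $e$ and $f$ minimal in $\theta(P_n)$ and fixed by $\sigma^\varphi$, we see that every simple $S_n$-module occurs in $V$ with infinite multiplicity. So $V$ contains a free module with a basis $\zeta_j=z_j^\circ\xi_\varphi$, $1\le j\le m$.

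The vector $(\zeta_j)_j$ is separating for $M_m(S_n)$. Hence the positive $M_m(S_n)_*$-valued measure $[T_{ij}]\mapsto\sum\mathsf m_{z_j,z_i}(\cdot)(T_{ij})$ has faithful total mass. Since $q>0$ everywhere, its convolution with $q$ is faithful at every point $s$. The resulting functional is faithful on $M_m(\mathcal S_n)$. It is then faithful on $M_m(\mathcal S)$, because the expectation is faithful.

(3) Let $T\in S_n$ be positive. By (7) and Lévy's continuity theorem, the positive measures $\mathsf m^k_{x,x}(\cdot)(T)$ associated with $\mathfrak r^k$ converge weakly to $\Omega_s(T)\,ds$. Their convolutions with $q$ converge pointwise, and the total masses converge. By Scheffé's lemma, the convolutions converge in $L^1$. Finitely many positive elements span $S_n$, so the claim follows. ∎

## 7. Proof of Theorem D

Enlarge $X=\{x_0,x_1,\dots\}$ so that it contains a strongly dense subset of the unit ball of $M$. Fix a faithful normal state $\omega$ on $\mathcal S$. For $\Omega\in\mathcal S_*$ put
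$$\|\Omega\|_g=\sup_te^{g(|t|)}\|\Omega(t)\|\in[0,\infty].$$

### 7.1. The induction

We construct realizations $\mathfrak r_n=(\theta_n,\psi_n)$ of $P_n$ with $\theta_{n+1}|_{P_n}=\theta_n$, numbers $\varepsilon_n>0$, and good measures $\mu_n$ with $\Lambda(\mu_n)<\varepsilon_n$. We write
$$\nu_n=\nu_{\mu_n},\qquad\Omega^n_{x,y}=\Omega_{x,y}^{\mathfrak r_n,\mu_n}.$$
Since $\mu_n$ is good, $\|\Omega^n_{x,y}\|_g<\infty$.

Start with the given $\psi_0$, with $\varepsilon_0=\varepsilon/2$, and with $\mu_0$ from Lemma 5. Put $F_{-1}=\emptyset$ and $\delta_{-1}=1$. Given stage $n$, make the following four choices **in this order**.

**(i) Test elements.** Put $m=n+1$. By Lemma 6(2), choose $z^n_1,\dots,z^n_m$ such that
$$\Gamma_n([T_{ij}])=\sum_{i,j}\Omega^n_{z^n_j,z^n_i}(T_{ij})$$
is faithful on $M_m(\mathcal S)$. Let $F_n=F_{n-1}\cup\{x_n,z_1^n,\dots,z_m^n\}$.

Choose $0<\delta_n\le\delta_{n-1}/2$ such that every positive normal functional $\Gamma$ on $M_m(\mathcal S)$ satisfies
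$$\|\Gamma-\Gamma_n\|\le2m^2\delta_n\ \Longrightarrow\ (\operatorname{Tr}\otimes\,\omega)(1-\operatorname{supp}\Gamma)<1/m.\tag{9}$$
This is possible because $\Gamma_n(1-\operatorname{supp}\Gamma)\le\|\Gamma-\Gamma_n\|$ and $\Gamma_n$ is faithful and normal.

**(ii) Candidates.** Apply Proposition 4 to $P_n\subset P_{n+1}$, $\mathfrak r_n$, $\mu_n$ and $F_n$. This gives realizations $\mathfrak r^k=(\theta^k,\varphi^k)$ of $P_{n+1}$ such that, locally uniformly in $t$,
$$K^{\mathfrak r^k}_{x,y}(t)\to\Omega^n_{x,y}(t)\qquad(x,y\in\operatorname{span}F_n).\tag{10}$$

The set $Y_n=\{a\in M:0\le a\le1,\ \psi_0(a)\ge1/(n+1)\}$ is $\sigma$-weakly compact. So $\psi_n\ge\beta$ on $Y_n$ for some $\beta>0$. Choose $\gamma\in(0,1]$ with $\mu_n\{s:e^s<\gamma\}\le\beta/2$, and put $\kappa_n=\gamma\beta/4$. By Proposition 4(b), $\varphi^k\ge\kappa_n$ on $Y_n$ for all large $k$.

**(iii) The next multiplier.** Put $\varepsilon_{n+1}=\min(\varepsilon_n/2,\kappa_n/4)$. By Lemma 5 and (8), choose a good $\mu_{n+1}$ with $\Lambda(\mu_{n+1})<\varepsilon_{n+1}$ and
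$$\|\nu_{n+1}*\Omega^n_{x,y}-\Omega^n_{x,y}\|<\delta_n/2\qquad(x,y\in F_n).$$

**(iv) The next realization.** Put $\mathfrak r_{n+1}=\mathfrak r^k$, with $k$ so large that, for all $x,y\in F_n$,
$$\|\psi_{n+1}-\psi_n\|<\varepsilon_n,\qquad\psi_{n+1}\ge\kappa_n\text{ on }Y_n,\tag{11}$$
$$\|\Omega^{n+1}_{x,y}-\Omega^n_{x,y}\|<\delta_n,\tag{12}$$
$$\|\Omega^{n+1}_{x,y}\|_g\le\|\Omega^n_{x,y}\|_g+\delta_n.\tag{13}$$

Each of these holds for large $k$. Condition (11) follows from Proposition 4(a) and (ii). Condition (12) follows from (10), Lemma 6(3), polarization and (iii).

For (13), the coefficients of $\Omega^{\mathfrak r^k,\mu_{n+1}}_{x,y}-\nu_{n+1}*\Omega^n_{x,y}$ are
$$\hat\nu_{n+1}(t)\,\big(K^{\mathfrak r^k}_{x,y}(t)-\Omega^n_{x,y}(t)\big).$$
The bracket has norm at most $2\|x\|\|y\|$ and tends to $0$ locally uniformly. The function $e^{g(|t|)}\hat\nu_{n+1}(t)$ is bounded, vanishes at infinity, and does not depend on $k$. So the difference tends to $0$ in $\|\cdot\|_g$. Since $\|\nu_{n+1}*\Omega^n_{x,y}\|_g\le\|\Omega^n_{x,y}\|_g$, we obtain (13).

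### 7.2. The limit state

By (11), $\psi_n$ converges in norm to a normal state $\psi=\psi\circ E_N$ with $\|\psi-\psi_0\|\le\varepsilon$. Also
$$\|\psi-\psi_{n+1}\|\le2\varepsilon_{n+1}\le\kappa_n/2,$$
so $\psi\ge\kappa_n/2$ on $Y_n$. Every nonzero positive contraction lies in some $Y_n$. Hence $\psi$ is faithful.

The $\theta_n$ define a $*$-homomorphism $\theta$ on $\bigcup P_n$ with $\psi\circ\theta=\rho$. Both states are faithful and normal, so $\theta$ extends to a normal embedding of $P$ in $N$. We identify $P$ with its image. By (F3), $\sigma^\psi$ restricts to $\sigma^\rho$ on each $P_n$, and hence on $P$. Let $E:M\to P$ be the $\psi$-preserving expectation.

Let $E_n$ and $\tilde E_n$ be the expectations of $M$ onto $P_n$ that preserve $\psi_n$ and $\psi$ respectively. For $z=E_n(x)-\tilde E_n(x)$ we have
$$\rho(z^*z)=(\psi_n-\psi)(z^*x)\le2\|x\|^2\|\psi_n-\psi\|.$$
By martingale convergence, $\tilde E_n(x)\to E(x)$ strongly. So $E_n(x)\to E(x)$ strongly as well.

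The groups $\sigma^{\psi_n}$ and $\sigma^\psi$ agree on $P_n$. Together with (F3), this gives $\sigma_t^{\psi_n}(x-E_n(x))\to\sigma_t^\psi(x-E(x))$ strongly. By (5),
$$K^{\mathfrak r_n}_{x,y}(t)(a\otimes b^{\rm op})\to\langle a(\Delta_\psi^{it}\zeta_x)b,\zeta_y\rangle\qquad\Big(a,b\in\bigcup_jP_j\Big).\tag{14}$$

### 7.3. Normality and decay

For $x,y\in F_n$, (12) shows that $\Omega_{x,y}=\lim_j\Omega^j_{x,y}$ exists in $\mathcal S_*$, with
$$\|\Omega_{x,y}-\Omega_{x,y}^n\|\le2\delta_n.\tag{15}$$
By (13), $\|\Omega_{x,y}\|_g\le\|\Omega^n_{x,y}\|_g+2\delta_n<\infty$.

Let $\mathcal H=L^2(M)\ominus L^2(P)$. The elements $TW_t$, with $T\in\bigcup S_j$, span a $\sigma$-weakly dense $*$-subalgebra $\mathcal A\subset\mathcal S$. It is the algebraic crossed product, as one sees in the algebras $L^\infty(\mathbb R;S_j)$. So it acts on $\mathcal H$ by
$$\Pi\big((a\otimes b^{\rm op})W_t\big)\zeta=a(\Delta^{it}_\psi\zeta)b.$$
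Since $\hat\nu_n(t)\to1$, (14) gives
$$\langle\Pi(T)\zeta_x,\zeta_y\rangle=\Omega_{x,y}(T)\qquad\Big(T\in\mathcal A,\ \ x,y\in\bigcup_n F_n\Big).$$

By Kaplansky's density theorem, $\Omega_{x,x}$ is positive on $\mathcal S$. The cyclic representation generated by $\zeta_x$ is therefore the restriction to $\mathcal A$ of the normal GNS representation of $\Omega_{x,x}$. The vectors $\zeta_x$, $x\in X$, are total in $\mathcal H$. Hence $\Pi$ extends to a normal representation of $\mathcal S$. By normality, the extension gives the original left and right actions of all of $P$.

The bound $\|\Omega_{x,y}\|_g<\infty$ now proves assertion 2.

### 7.4. Multiplicity

Separable normal $\mathcal S$-modules are classified by equivalence classes of projections in $B(\ell^2)\,\bar\otimes\,\mathcal S$. Let $e$ correspond to $\mathcal H$.

For $m=n+1$, the submodule generated by $\zeta_{z^n_1},\dots,\zeta_{z^n_m}$ corresponds to the support $s_m\in M_m(\mathcal S)$ of the positive functional
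$$[T_{ij}]\mapsto\sum_{i,j}\Omega_{z_j^n,z_i^n}(T_{ij}).$$
So $s_m\precsim e$. By (15) and (9), $(\operatorname{Tr}\otimes\,\omega)(1_m-s_m)<1/m$. Hence $s_m\to1$ strongly in $B(\ell^2)\,\bar\otimes\,\mathcal S$. In particular, $e$ has central support $1$.

Suppose that $ez$ were finite for some nonzero central projection $z$. There would be a nonzero normal semifinite trace $\mathcal T$ supported under $z$ with $\mathcal T(ez)<\infty$. By lower semicontinuity,
$$0<\mathcal T(z)\le\liminf_m\mathcal T(s_mz)\le\mathcal T(ez)<\infty .$$
This is impossible, because $z$ is properly infinite.

Thus $e$ is properly infinite with central support $1$, and so $e\sim1$. The module $\mathcal L\otimes\ell^2$ is faithful and has properly infinite commutant, so it also corresponds to $1$. Therefore $\mathcal H\cong\mathcal L\otimes\ell^2$ as $\mathcal S$-modules. This is assertion 1. ∎

## 8. The remaining statements

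**Proof of Theorem A.** Faithful normal states are dense in the normal states, and (H) holds for $N=M$. Apply Theorem D to $(P,\rho)=(A,\tau)$, for which $\Delta_\rho=1$. The group $\Delta_\psi^{it}$ is trivial on $L^2(A)$ and is a multiple of $\lambda$ on its orthogonal complement. Its invariant vectors are therefore exactly $L^2(A)$, so $M_\psi=A$. Properties 2 and 3 are the two conclusions of Theorem D. ∎

**Proof of Corollary B.** For (1), take $A=\mathbb C$.

For (2) and (3), let $D\subset A$ be diffuse and let $u\in\mathcal U(M)$ satisfy $uDu^*\subset A$. We claim that $u\in A$. Choose unitaries $v_n\in D$ tending weakly to $0$. The vector $\zeta=(u-E(u))\xi_\psi$ satisfies $(uv_nu^*)\zeta v_n^*=\zeta$. In a multiple of the coarse bimodule, $\langle a_n\zeta v_n^*,\zeta\rangle\to0$ for every bounded sequence $(a_n)$ in $A$, as one checks on elementary tensors. Hence $\zeta=0$, which proves the claim.

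So if $A$ is diffuse, it contains both its relative commutant and its normalizer. Now take $A=R$ and $A=L^\infty[0,1]$. ∎

**Proof of Proposition C.** (1) Every amenable tracial algebra occurs, by Theorem A. Conversely, a centralizer is tracial and is the range of an expectation, so it is amenable when $M$ is amenable.

For a free Araki–Woods factor, [HSV19, Theorem 5.1] shows that a nonamenable centralizer has a nonamenable corner conjugate to a corner of the centralizer of the free quasi-free state. That centralizer is $\mathbb C$ when the representation is weakly mixing. So all centralizers are amenable in this case too.

(2) This is the classical logarithmic integral condition. Since $x\xi_\psi\in\operatorname{dom}\Delta_\psi^{1/2}$, the function $f(t)=\langle\Delta_\psi^{it}x\xi_\psi,x\xi_\psi\rangle$ extends to a bounded continuous function on $\{-1\le\operatorname{Im}z\le0\}$ that is holomorphic in the interior. It is not identically zero, because $f(0)>0$. Hence $\log|f|$ is integrable for harmonic measure at $-i/2$, whose density on $\mathbb R$ is $1/(2\cosh\pi t)$. Since $\log|f(t)|\le\text{const}-g(|t|)$, condition (1) follows. ∎
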